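\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\DS}{\mathrm{DS}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\bs}{\backslash}
\newcommand{\fam}{\mathcal S_k^{\flat}}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}

\begin{document}

\title{Low-lying zeros for Siegel modular forms beyond the interval $(-2,2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
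Assuming the Generalized Riemann Hypothesis, we find the density of low-lying zeros of the spinor $L$-functions of Siegel cusp forms of genus $2$, level $1$ and a single large weight $k$, counted without weights, for test functions with Fourier support in $(-7/3,7/3)$. It is the density of $\SO(\mathrm{even})$ or $\SO(\mathrm{odd})$, according to the parity of $k$. This contains a conjecture made by Kowalski, Saha and Tsimerman for the interval $(-1,1)$. The main tool is an unconditional summation formula in which the Kloosterman sums of $\GSp(4)$ are replaced by the automorphic spectra of $\GL(1)$ and $\GL(2)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

How closely does a family of cusp forms on a group of higher rank follow the random matrix model of Katz and Sarnak~\cite{KS}? Equidistribution of the local components suggests a symmetry type, but it only controls small primes. The finer features of the model come from primes larger than the conductor. In this paper we reach primes larger than the \emph{square} of the conductor, for the family of Siegel cusp forms of genus $2$.

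Let $\fam$ be a Hecke basis of the orthogonal complement of the Saito--Kurokawa lifts in the space of cusp forms of weight $k$ on $\Sp(4,\Z)$. It has $\asymp k^3$ elements. For $F\in\fam$, the spinor $L$-function $L(s,F)$ is the $L$-function of a cuspidal representation $\Pi_F$ of $\GL(4)$. Its analytic conductor is $\asymp k^2$ and its root number is $(-1)^k$. By \emph{GRH} we mean the Riemann Hypothesis for the cuspidal $L$-functions of $\GL(n)$ over $\Q$ with $n\leq5$, and for $L(s,\Pi_F\times\Pi_F)$. Put
$$
D_\varphi(F)=\sum_{\gamma}\varphi\Bigl(\frac{\gamma}{\pi}\log k\Bigr),
$$
where $\frac12+i\gamma$ runs over the non-trivial zeros of $L(s,F)$.

\begin{theorem}[Low-lying zeros]\label{th:main}
Assume GRH. Let $\varphi$ be an even Schwartz function such that $\hat\varphi$ has compact support in $(-7/3,7/3)$. Then
$$
\frac1{|\fam|}\sum_{F\in\fam}D_\varphi(F)=\int_\R\varphi(x)W_k(x)\,dx+O_\varphi\Bigl(\frac{\log\log k}{\log k}\Bigr),
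$$
where
$$
W_k(x)=1+\frac{\sin2\pi x}{2\pi x}\quad(k\text{ even}),\qquad
W_k(x)=1-\frac{\sin2\pi x}{2\pi x}+\delta_0(x)\quad(k\text{ odd}).
$$
\end{theorem}

\begin{corollary}\label{cor}
Assume GRH. As $k\to\infty$ over even integers, $L(\frac12,F)\neq0$ for a proportion at least $\frac{121}{196}-o(1)$ of the $F\in\fam$. As $k\to\infty$ over odd integers, $L'(\frac12,F)\neq0$ for a proportion at least $\frac{187}{196}-o(1)$.
\end{corollary}

The study of these zeros was begun by Kowalski, Saha and Tsimerman~\cite{KST}. They counted $F$ with a weight proportional to the square of a Fourier coefficient, and found the \emph{symplectic} density for support in $(-4/15,4/15)$. Zhao~\cite{Zhao} extended this to $(-1,1)$. The authors of~\cite{KST} attributed the symplectic answer to the central values hidden in the weight. They conjectured that, for even $k$ and support in $(-1,1)$, the unweighted average tends to $\hat\varphi(0)+\frac12\varphi(0)$, and they pointed to larger supports as a way of telling the orthogonal types apart. Theorem~\ref{th:main} proves the conjecture under GRH and goes well past this transition. (Their average includes the $O(k)$ Saito--Kurokawa lifts, whose zeros on the critical line do not affect the limit.)

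Earlier unweighted results rest on Arthur's trace formula. They are due to Shin and Templier~\cite{ST} and to Kim, Wakatsuki and Yamauchi~\cite{KWY1,KWY2}, who also use $n$-level densities to separate the orthogonal types. The results of the latter authors do not need GRH, but the support must be much smaller than $(-1,1)$. Maass forms on $\GSp(4)$ with harmonic weights are treated by Comtat, Lesesvre and Man~\cite{CoLM}.

For comparison, Iwaniec, Luo and Sarnak~\cite{ILS} obtain under GRH the support $(-1,1)$ for forms of a single weight on $\SL(2,\Z)$, and $(-2,2)$ on average over the weight or in the level aspect. Larger supports are known after averaging over the level~\cite{BCL,CLM}. Theorem~\ref{th:main} involves no average over the weight or the level.

\subsection{The summation formula}

The papers~\cite{KST,Zhao}, like the work on moments in~\cite{Bl,BD}, use Kitaoka's formula, from which central values cannot be separated. We replace $F$ by the generic member of its packet and use Whittaker coefficients. These carry only the mild weight $L(1,F,\Ad)^{-1}$.

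The resulting Kuznetsov formula has three families of Kloosterman sums. We do not estimate any of them. Instead we expand them in automorphic forms on $\GL(1)$ and $\GL(2)$, and identify the coefficients as gamma factors. The precise statement is Theorem~\ref{th:formula}. Schematically, the harmonic average of the $n$-th Hecke eigenvalue is
\begin{equation}\label{eq:sketch}
\mathbf 1_{n=1}+\sum_{\chi\text{ on }\GL(1)}\frac{\overline{\chi(n)}}{\sqrt n}\,\gamma(F\times\chi)
+\sum_{\tau\text{ on }\GL(2)}\frac{\overline{\lambda_\tau(n)}}{\sqrt n}\,\frac{\gamma(F\times\tau)}{\gamma(\omega_\tau)},
\end{equation}
where $\omega_\tau$ is the central character. The first sum appears at $n\approx k^2$, and its trivial character produces the transition at support $1$. The second appears at $n\approx k^4$. For $n=k^4d^2$, its main part consists of about $d^3k^2$ terms of size $(ndk)^{-1/2}$. Using GRH for $\tau$, we can therefore sum over primes as long as $d<k^{1/3}$. This gives the number $7/3$.

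A difficulty is that the discrete series attached to $F$ lies next to a wall and is not integrable. We single it out as the ground state of a Schr\"odinger operator, and remove the other representations with a wave operator.

Several ingredients come from earlier work. Gamma factors were written as transforms of Bessel functions by Cogdell and Piatetski-Shapiro~\cite{CPS2}, and Qi derived formally a formula of the same nature for $\GL(3)\times\GL(2)$ (see the introduction of~\cite{Qi}). Applying GRH to a dual $\GL(2)$ spectrum is the strategy of Baluyot, Chandee and Li~\cite{BCL}. We remove Eisenstein series as Lindenstrauss and Venkatesh do~\cite{LV}, and harmonic weights as in~\cite{ILS}.

Section~\ref{s:local} contains the local theory, and Section~\ref{s:global} the summation formula. Both are unconditional. We sum over primes in Section~\ref{s:primes}, and prove Theorem~\ref{th:main} and Corollary~\ref{cor} in Section~\ref{s:app}.

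\subsection{Notation}

\begin{itemize}
\item We fix $\alpha<7/3$ with $\hat\varphi$ supported in $[-\alpha,\alpha]$, and $\eta>0$ small in terms of $\alpha$. The weight $k$ is large, $\ell=k-1$ and $R=\log(k^2)$. Implied constants may depend on $\varphi$ and $\eta$, except in exponents $O(\eta)$, where they are absolute.
\item $\psi$ is the standard character of $\A/\Q$. Additive measures are self-dual, and $d^\times y=dy/|y|$. We put $\tilde V(s)=\int_0^\infty V(x)x^{s-1}dx$, and write $\int_{(\sigma)}$ for $\frac1{2\pi i}\int_{\mathrm{Re}\,s=\sigma}$.
\item $c(\cdot)$ is the conductor and $C(\cdot)$ the analytic conductor. $\DS_b$ is the discrete series of $\GL(2,\R)$ of weight $b$, or its parameter. We put $a(y)=\diag(y,1)$, and $N_2=\{n(x)\}$ is the upper unipotent subgroup of $\GL(2)$.
\item $G=\mathrm{PGSp}(4)\simeq\SO(5)$, for the form with $\langle e_1,e_4\rangle=\langle e_2,e_3\rangle=1$. The standard maximal compact subgroups are $K_v$. The upper unipotent subgroup $N$ has the character $\psi(n)=\psi(n_{12}+n_{23})$.
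\item For $g\in\GL(2)$ let $\iota(g)=\diag(\det g,g,1)\in G$, and let $[\beta_1,\beta_2]=\iota(\diag(\beta_1,\beta_2))$. The modulus character is $\delta([\beta_1,\beta_2])=|\beta_1^3\beta_2|$.
\item For a column vector $\xi$, put
$$
u(\xi,z)=\begin{pmatrix}1&\xi_2&-\xi_1&z\\&1&&-\xi_1\\&&1&-\xi_2\\&&&1\end{pmatrix},\quad
w=\begin{pmatrix}&&&1\\&1\\&&1\\-1\end{pmatrix},\quad
w'=\begin{pmatrix}&&1\\&&&-1\\-1\\&1\end{pmatrix}.
$$
The $u(\xi,z)$ form the Klingen unipotent radical $U$, and the $\iota(n(b))u({}^t(c,0),z)$ form the Siegel unipotent radical $U'$. We write $\|u(\xi,z)\|$ for the norm of the vector $(1,\xi,z)$. We have
\begin{equation}\label{eq:conj}
\begin{gathered}
\iota(g)u(\xi,z)=u(g\xi,z\det g)\iota(g),\\
w\iota(g)=\iota(g/\det g)w,\qquad w'[\beta_1,\beta_2]=[\beta_1^{-1},\beta_2]w'.
\end{gathered}
\end{equation}
\item An \emph{index} is a pair $t=(t_1,t_2)$ of positive integers with $t_2\mid t_1$. Let $\lambda_\pi(t)$ be the product over $p$ of the characters of $\Sp(4,\mathbb C)$ of highest weight $(v_p(t_1),v_p(t_2))$, evaluated at the Satake parameters of $\pi$. The functions $\lambda(t)$ are orthonormal for the product $\mu$ of the Sato--Tate measures. We put $\lambda_\pi(p)=\lambda_\pi(p,1)$.
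\end{itemize}

\section{Whittaker models}\label{s:local}

\subsection{Orbital integrals}

Let $E=\Q_v$, and identify groups with their $E$-points. Let $f\in C_c^\infty(N\bs G,\psi)$, assumed spherical if $v$ is finite. The Whittaker--Plancherel theorem (\cite[Ch.~15]{Wal}, \cite[\S2]{BP}) gives
$$
f(g)=\int f_\pi(g)\,d\pi .
$$
Here $\pi$ runs over the tempered generic representations, and $f_\pi$ lies in the Whittaker model of $\pi$. On $[\beta_1,\beta_2]K_v$, the function $f_\pi$ is bounded by $\delta^{1/2}$ times a power of a logarithm, and it decays rapidly in $|\beta_1/\beta_2|$, in $|\beta_2|$ and in $\pi$. Define
$$
O_f(y)=\int_{U'}f([y,1]w'u)\overline{\psi(u)}\,du,\qquad
\Phi_f(g)=\int_Uf(\iota(g)wu)\overline{\psi(u)}\,du .
$$

\begin{lemma}\label{lm:iwasawa}
For $u\in U$ we have $wu\in\iota(g_u)u^*K_v$, with $u^*\in U$, $\|u^*\|=\|u\|$ and $|\det g_u|=\|u\|^{-2}$. For $u\in U'$ we have $w'u\in N[\beta_1,\beta_2]K_v$, with $|\beta_1|\leq1$ and $|\beta_1\beta_2|\leq1$, and $\beta_1\to0$ as $u\to\infty$.
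\end{lemma}

\begin{proof}
Write $wu=\diag(r,g',r^{-1})u^*\kappa$ in $\Sp(4)$. The last rows give $|r|^{-1}=\|u\|$, and the first rows give $|r|\|u^*\|=1$. Take $g_u=rg'$. For the second claim, $|\beta_1\beta_2|^{-1/2}$ is the norm of the last row of $w'u$, and $|\beta_1|^{-1}$ is the norm of the exterior product of its last two rows.
\end{proof}

It follows that $\Phi_f\cdot V(|\det|)$ lies in $C_c^\infty(N_2\bs\GL(2),\psi)$ for every $V\in C_c^\infty(\R_{>0})$.

\subsection{The key relation}

On $N_2\bs\GL(2)$ we use the invariant measure $dg=|\det g|^{-1}d^\times(\det g)\,dv$, where $v=(0,1)g$. Let $\tau$ be a unitary generic representation of $\GL(2,E)$ with central character $\omega$. Let $\theta\in[0,\frac12)$ be its exponent, so that $\theta=0$ if $\tau$ is tempered. For $\Phi\in C_c^\infty(N_2\bs\GL(2),\psi)$, define $\Phi_\tau$ in the Whittaker model of $\tau$ by requiring
$$
\int\Phi_\tau(a(y))\overline{W'(a(y))}\,d^\times y=\int\Phi(g)\overline{W'(g)}\,dg
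$$
for all $W'$ in that model. The Bessel distribution of $\tau$ is $J_\tau(\Phi)=\Phi_\tau(1)$.

\begin{proposition}\label{pr:key}
Let $V\in C_c^\infty(\R_{>0})$.

\emph{(1)} For a unitary character $\chi$ of $E^\times$ and $0<\sigma<1$,
$$
\int O_f(y)\overline{\chi(y)}V(|y|)\frac{d^\times y}{|y|^{1/2}}=\int_{(\sigma)}\tilde V(s)M_f(s,\chi)\,ds,\qquad
M_f(s,\chi)=\pm\int\gamma(s,\pi\times\chi)f_\pi(1)\,d\pi .
$$

\emph{(2)} For $\frac12<\sigma<1-\theta$,
\begin{equation}\label{eq:key}
J_\tau\bigl(\Phi_fV(|\det|)\bigr)=\pm\int_{(\sigma)}\tilde V(s)\int\frac{\gamma(s,\pi\times\tau)}{\gamma(2s-1,\omega)}f_\pi(1)\,d\pi\,ds .
\end{equation}
The signs are powers of $\chi(-1)$ and of $\omega(-1)$ respectively.
\end{proposition}

\begin{proof}
We use the local functional equations of Novodvorsky's integrals~\cite{Nov}. These are the Rankin--Selberg integrals for $\SO(5)\times\GL(n)$, $n=1,2$, and their gamma factors are those of the Langlands parameters~\cite{So1,So2,Kap}. Let $W$ lie in the Whittaker model of a tempered $\pi$.

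We begin with (2). Let $j$ embed $\SL(2)$ in the four corners of $G$. For $h\in\SL(2,E)$ with bottom row $v$, put
\begin{align*}
A(v)&=\int W(\iota(g)j(h))\overline{W'(g)}\,\omega(\det g)|\det g|^{s-1}dg,\\
B(v)&=\int W(\iota(g)j(h))\overline{W'(g)}\,|\det g|^{-s}dg .
\end{align*}
Both converge absolutely for $\theta<\sigma<1-\theta$, and $B(cv)=\omega(c)^{-1}|c|^{-2s}B(v)$. The zeta integrals for $(\tau,s)$ and $(\tilde\tau,1-s)$ are the integrals of $A$ and $B$ against Schwartz functions on $E^2$. Their functional equation says that the symplectic Fourier transform of $B$ is $\pm\gamma(s,\pi\times\tau)A$.

Use the coordinates $v=c(1,z)$ and Tate's functional equation in $c$. For $\sigma>\frac12$, the value of this Fourier transform at $(0,1)$ is then $\pm\gamma(2s-1,\omega)\int B(1,z)dz$. Hence
\begin{equation}\label{eq:star}
\iint W(\iota(g)wu(0,z))\overline{W'(g)}|\det g|^{-s}dg\,dz=\pm\frac{\gamma(s,\pi\times\tau)}{\gamma(2s-1,\omega)}A(0,1),
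\end{equation}
and the left side converges absolutely.

Apply this to the right translate of $f_\pi$ by $u(\xi,0)$. By~\eqref{eq:conj}, the translation inserts a factor $\psi((0,1)g\xi)$ in $A(0,1)$. Multiply by $\phi(\xi)\overline{\psi(\xi_2)}\tilde V(s)$, where $\phi$ is a Schwartz function, and integrate over $\xi$, $\pi$ and $s$. All bounds are polynomial in $\xi$, so Fubini's theorem applies. The factor $\psi((0,1)g\xi)$ becomes $\hat\phi((0,1)g-(0,1))$.

Now let $\hat\phi$ run through a compactly supported approximate identity, so that $\phi\to1$. The left side is an integral over a fixed compact set, and tends to $\int\Phi_fV(|\det|)\overline{W'}dg$. On the right, the integral over $g$ tends to
$$
\int f_\pi([y,1])\,\omega(y)|y|^{s-2}\,\overline{W'(a(y))}\,d^\times y,
$$
and the convergence is dominated. Since $W'(a(y))$ can be any function in $C_c^\infty(E^\times)$, this determines $(\Phi_fV)_\tau(a(y))$. Taking $y=1$ gives~\eqref{eq:key}.

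For (1), the zeta integral is
$$
Z(s,W,\chi)=\iint W\Bigl(\iota\begin{pmatrix}y&0\\x&1\end{pmatrix}\Bigr)\chi(y)|y|^{s-3/2}dx\,d^\times y .
$$
It converges absolutely for $\sigma>0$. Its functional equation $Z(1-s,w'W,\bar\chi)=\pm\gamma(s,\pi\times\chi)Z(s,W,\chi)$ reads
$$
\iint W([y,1]w'u(0,z))\overline{\chi(y)}|y|^{-1/2-s}dz\,d^\times y=\pm\gamma(s,\pi\times\chi)Z(s,W,\chi).
$$
Translate $f_\pi$ by $u({}^t(c,0),0)\iota(n(b))$, and integrate against $\phi_1(c)\phi_2(b)\overline{\psi(b)}\tilde V(s)$ as before. The translation by $c$ inserts $\psi(xc)$ in $Z$, so the limit $\phi_1\to1$ forces $x=0$. The translation by $b$ then inserts $\psi(yb)$, so the limit $\phi_2\to1$ forces $y=1$. What remains of $Z$ is $f_\pi(1)$.
\end{proof}

\subsection{Finite places}

Let $E=\Q_p$. For an index $t$, whose prime-to-$p$ part we ignore here, put
$$
f_{t,p}=\int\lambda_\pi(t)W_\pi^0\,d\mu(\pi),
$$
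where $W^0_\pi$ is the spherical Whittaker function with $W_\pi^0(1)=1$. By the Casselman--Shalika formula, $f_{t,p}$ is supported on $N[t_1,t_2]K_p$ and equals $\delta^{1/2}$ at $[t_1,t_2]$. For this function, $f_\pi(1)d\pi=\lambda_\pi(t)d\mu(\pi)$.

By Lemma~\ref{lm:iwasawa}, $\Phi_{f_{t,p}}=\sum_{i\geq0}\Phi^{(i)}$, where $\Phi^{(i)}$ comes from $\|u\|=p^i$ and is supported on $|\det g|=p^{2i}|t_1t_2|_p$. Put
$$
b_p(i,t;\tau)=L(1,\tau\times\tilde\tau)J_\tau(\Phi^{(i)}),\qquad M_p(s,\chi;t)=M_{f_{t,p}}(s,\chi).
$$

\begin{lemma}\label{lm:b}
We have $b_p(i,t;\tau)=0$ unless $c(\tau)\mid p^i$. For unramified $\tau$,
$$
b_p(0,(1,1);\tau)=1,\qquad b_p(0,(p,1);\tau)=\overline{\lambda_\tau(p)}/p .
$$
If $\theta\leq7/64$, then $b_p(i,t;\tau)\ll|t_1|_p^{-1}p^{i(1+2\eta)}c(\omega)^{-1/2+2\eta}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lm:iwasawa}, $\Phi^{(i)}$ is a combination of right translates of functions
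$$
g\mapsto\psi((0,1)g\xi)f_{t,p}(\iota(g)),\qquad \xi\in p^{-i}\Z_p^2 .
$$
On their support, $(0,1)g$ is integral. So each is invariant under the stabilizer of $\xi\bmod\Z_p^2$ in $\GL(2,\Z_p)$. A generic representation with a vector fixed by this group has conductor dividing $p^i$.

Next, $\Phi^{(0)}=f_{t,p}\circ\iota$. The volume of $N_2\bs N_2a(p^e)\GL(2,\Z_p)$ is $p^e(1-p^{-1})(1-p^{-2})$. The spherical Whittaker function of $\tau$ has squared norm $(1-p^{-1})(1-p^{-2})L(1,\tau\times\tilde\tau)$ and value $p^{-1/2}\lambda_\tau(p)$ at $a(p)$. This gives the two formulas.

For the bound, apply~\eqref{eq:key} with $\sigma=\frac12+\eta$, taking for $V$ a dilate of a fixed function that isolates $\Phi^{(i)}$. On this line $\gamma(s,\pi\times\tau)\ll1$ and $\gamma(2s-1,\omega)^{-1}\ll c(\omega)^{-1/2+2\eta}$. Finally $\lambda_\pi(t)\ll|t_1|_p^{-1}$ for tempered $\pi$.
\end{proof}

\begin{lemma}\label{lm:M}
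Let $\chi$ be ramified. Then $M_p(s,\chi;t)$ vanishes if $p\mid t_1$, and otherwise equals $c(\chi)^{2-4s}$ times a constant of modulus $1$. If $\chi$ is unramified and $x=\chi(p)p^{-s}$, then
\begin{gather*}
M_p(s,\chi;(1,1))=(1-p^{-1})(1+x^2)+x^4,\\
M_p(s,\chi;(p,1))=\overline{\chi(p)}p^{s-1}+O(p^{-\sigma})\qquad(\tfrac12\leq\sigma\leq1-\eta).
\end{gather*}
\end{lemma}

\begin{proof}
In the ramified case, $\gamma(s,\pi\times\chi)=\gamma(s,\chi)^4$ does not depend on $\pi$. In the unramified case it equals
$$
\bigl(1-\lambda(p)x+(1+\lambda(p,p))x^2-\lambda(p)x^3+x^4\bigr)\sum_{e\geq0}\lambda(p^e,1)(px)^{-e}.
$$
Both claims follow by orthonormality.
\end{proof}

\subsection{The real place}

Let $E=\R$, and let $\pi_k$ be the generic discrete series with parameter $\DS_{2\ell}\oplus\DS_2$. Normalize the Casimir operator $\Omega$ to act by $z_1^2+z_2^2$ when the infinitesimal character is $\diag(z_1,z_2,-z_2,-z_1)$. Put
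$$
\Delta=(\ell-\tfrac12)^2+\tfrac14-\Omega ,
$$
and let $\Delta_\pi$ be its eigenvalue on $\pi$. Thus $\Delta_{\pi_k}=0$.

The identity component of $K_\infty$ is $K^0=\SO(3)\times\SO(2)$. Let $\rho$ be its representation of spin $\ell$ and weight $\pm1$. Let $Z_1$ and $Z_2$ be the weight operators on $\rho$ of the groups $\SO(2)\subset\SL(2,\R)$ attached to the long and the short simple root. With a suitable choice of the sign and of the standard spin operators $J_1,J_2,J_3$, we have
$$
Z_1=J_3+1,\qquad Z_2=2J_1 .
$$

\begin{lemma}\label{lm:gap}
Let $\pi$ be irreducible and unitary, and contain $\rho$. Assume that $\pi$ is a generic discrete series, or a constituent of a representation induced from a twisted discrete series of a proper Levi subgroup, with twisting exponents of real part at most $15/34$ in absolute value. Then one of the following holds:
\begin{enumerate}
\item $\pi=\pi_k$;
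\item the inducing parameter is $\DS_{2\ell}\oplus\chi\oplus\chi^{-1}$ with $\chi=|\cdot|^z\mathrm{sgn}^e$, and $\Delta_\pi=\frac14-z^2\geq\frac1{20}$;
\item $\Delta_\pi\geq\ell/2$.
\end{enumerate}
Moreover, if $\Delta_\pi\leq\ell^2/4$, the parameter contains some $\DS_b$ with $b\geq\ell$.
\end{lemma}

\begin{proof}
Consider the generic discrete series with parameter $\DS_{2a}\oplus\DS_{2a'}$, $a>a'\geq1$. Up to the sign of the second entry, its $K^0$-types are obtained from $(a,a')$ by adding the non-compact roots $(0,1)$ and $(1,\pm1)$; see~\cite[Th.~9.20]{Kn}. Hence $a\leq\ell$ and $a+a'\leq\ell+1$. If $a=\ell$, then $\pi=\pi_k$. Otherwise $\Omega=(a-\frac12)^2+(a'-\frac12)^2\leq(\ell-\frac32)\ell$, which gives (3).

For induced representations we use Frobenius reciprocity. If the parameter is $\DS_{2a}\oplus\chi\oplus\chi^{-1}$, then $Z_2$ has an eigenvalue of modulus at least $2a$. So $a\leq\ell$, and $\Omega=(a-\frac12)^2+z^2$ gives (2) or (3). If it is $\DS_b|\cdot|^z\oplus\DS_b|\cdot|^{-z}$, the same argument with $Z_1$ gives $b\leq\ell+1$, so $\Omega\leq\frac12\ell^2+\frac12$. For the Borel subgroup, $\Omega\leq\frac12$. The last claim follows from these values of $\Omega$.
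\end{proof}

\begin{lemma}\label{lm:trial}
There is a unit vector $\Theta\in C_c^\infty(N\bs G,\psi)$ of type $\rho$, supported where $\beta_1\asymp\beta_2\asymp k$, whose right derivatives of order $j$ have $L^2$-norm $O_j(k^j)$, and such that $\langle\Delta\Theta,\Theta\rangle\leq\frac18$.
\end{lemma}

\begin{proof}
Take $\Theta$ supported on the identity component, with
$$
\Theta([e^{x_1},e^{x_2}]\kappa)=\delta^{1/2}\langle\rho(\kappa)v_0,g(x)\rangle,
$$
where $g$ takes values in the space of $\rho$, and $v_0$ is scaled so that $\|\Theta\|^2=\int\|g\|^2dx$. Put $y_1=2\pi e^{x_1-x_2}$ and $y_2=2\pi e^{x_2}$. For an $\mathfrak{sl}_2$-triple we have $X_+X_-+X_-X_+=2X_+^2-2X_+(X_+-X_-)-H$. Applying this to each positive root shows that $\Omega$ acts on $g$ by
\begin{equation}\label{eq:toda}
\partial_1^2+\partial_2^2-2y_1^2+2y_1Z_1-y_2^2+y_2Z_2 .
\end{equation}
We will use the identity
\begin{equation}\label{eq:morse}
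\bigl((y\partial_y)^2-y^2+2ny\bigr)\,y^{n-1/2}e^{-y}=(n-\tfrac12)^2\,y^{n-1/2}e^{-y}.
\end{equation}

Let $r=y_1y_2/\ell$, which depends only on $x_1$. Take $g=g_1(r)g_2(y_2)v(r/\ell)$, with the following choices.
\begin{itemize}
\item $v(\vartheta)$ is the unit vector with $J_1v=\ell v$, rotated by the angle $\vartheta$ towards the third axis. Thus $\langle J_1v,v\rangle=\ell\cos\vartheta$, $\langle J_3v,v\rangle=\ell\sin\vartheta$ and $\|v'\|^2=\ell/2$.
\item $g_2$ is the normalized product of $y_2^{\ell-1/2}e^{-y_2}$ with a fixed cutoff in $y_2/\ell$, equal to $1$ near $1$. The cutoff causes exponentially small errors, and $y_2/\ell\to1$ in mean for the measure $g_2^2dx_2$.
\item $g_1\in C_c^\infty(\R_{>0})$ is a fixed real unit vector with
$$
I=\int\bigl((2r-r^2)g_1^2-(rg_1')^2\bigr)\frac{dr}r>\frac16 .
$$
It exists, since $r^{1/2}e^{-r}$ gives the value $\frac14$ by~\eqref{eq:morse}.
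\end{itemize}
The derivative of $v$ contributes $O(1/\ell)$ to $\langle\Omega\Theta,\Theta\rangle$. The expectation at $v(r/\ell)$ of the potential in~\eqref{eq:toda} is
$$
(2\ell y_2-y_2^2)+(-2y_1^2+2y_1+2y_1r-r^2y_2/\ell)+O(\ell^{-2}).
$$
The second bracket tends to $2r-r^2$ in mean. By~\eqref{eq:morse} with $n=\ell$, we get $\langle\Omega\Theta,\Theta\rangle=(\ell-\frac12)^2+I+o(1)$, as required.

Finally, in Iwasawa coordinates a right derivative is a combination of $\partial_1$, $\partial_2$, $y_1$, $y_2$ and generators of $K^0$. Each of these costs a factor $O(k)$.
\end{proof}

Let $d\mu_\infty(\pi)=\langle\Theta_\pi,\Theta\rangle d\pi$ be the spectral measure of $\Theta$. It is a probability measure on tempered representations. By Lemma~\ref{lm:gap}, $\Delta_\pi\geq\frac14$ on its support unless $\pi=\pi_k$. Call $\pi$ \emph{good} if $\Delta_\pi\leq\ell^2/4$. Markov's inequality gives
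\begin{equation}\label{eq:mass}
\mu_\infty(\pi_k)\geq\tfrac12,\qquad\mu_\infty(\pi\text{ is not good})\ll k^{-2}.
\end{equation}

Call a function $m$ \emph{admissible} if $m\ll1$ on $[0,\infty)$ and $m(x^2)$ is the cosine transform of a measure supported in $[0,\eta\log k+2]$. The wave equation for~\eqref{eq:toda} has unit speed of propagation. So $\Theta_m=m(\Delta)\Theta$ is smooth and supported where $k^{1-2\eta}\leq\beta_1,\beta_2\leq k^{1+2\eta}$.

On vectors of type $\rho$, the Laplacian of $G$ is $\Delta$ plus a constant of size $O(k^2)$, and so it commutes with $m(\Delta)$. By elliptic regularity, $\Theta_m$ satisfies the same derivative bounds as $\Theta$. By Sobolev's inequality they hold pointwise, up to a fixed power of $k$. Our test function at the real place is
$$
f_m(g)=\iint\Theta_m(g\beta\kappa)\overline{\Theta(\beta\kappa)}\,\delta(\beta)^{-1}d\beta\,d\kappa,\qquad \beta=[\beta_1,\beta_2].
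$$
It satisfies $(f_m)_\pi(1)d\pi=m(\Delta_\pi)d\mu_\infty(\pi)$. We write $O_\infty$, $\Phi_\infty$ and $M_\infty$ for its transforms, and $|\tau|$ for the norm of the infinitesimal character of $\tau$.

\begin{lemma}\label{lm:support}
We have $O_\infty(y)=0$ for $|y|<k^{2-3\eta}$, and $\Phi_\infty(g)=0$ for $|\det g|<k^{4-5\eta}$. Let $V$ be fixed, let $k^{4-6\eta}\leq X\leq k^6$, and put $T=X^{1/2}k^{-1+6\eta}$. Then for $|\tau|\geq T$ and every $A>0$,
$$
J_\tau\bigl(\Phi_\infty V(|\det|/X)\bigr)\ll_A(k|\tau|)^{-A}.
$$
\end{lemma}

\begin{proof}
Insert the definition of $f_m$, move $\beta$ to the left of $w'$ or $w$ by~\eqref{eq:conj}, and apply Lemma~\ref{lm:iwasawa}. For $O_\infty$ we find $|y|/\beta_1\geq k^{1-2\eta}$. For $\Phi_\infty$ we find
$$
1\leq\|u\|^2\ll|\det g|\,k^{-4+4\eta}.
$$
This proves the claims on the supports.

It also expresses $\Phi_\infty$, where $|\det g|\asymp X$, as a superposition of right translates of the functions
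$$
g\mapsto\psi((0,1)g\xi)\,\Theta_m(\iota(g)\kappa),\qquad\|\xi\|\ll X^{1/2}k^{-2+2\eta}.
$$
The total mass, the translations and the supports are bounded by a fixed power of $k$. Since $\|(0,1)g\|\leq k^{1+2\eta}$, each right derivative of such a function costs $O(Tk^{-2\eta})$. The centre of the enveloping algebra commutes with translations. So applying a central element of degree $j$ to $\Phi=\Phi_\infty V(|\det|/X)$ costs $O_j((Tk^{-2\eta})^j)$, while it multiplies $J_\tau(\Phi)$ by its eigenvalue.

It remains to bound $J_\tau$ uniformly in $\tau$. Let $g_v\in\SL(2,\R)$ have bottom row $v$. The Cauchy--Schwarz inequality gives
$$
\|\Phi_\tau\|\leq\int\Bigl(\int|\Phi(a(y)g_v)|^2|y|^{-2}d^\times y\Bigr)^{1/2}dv .
$$
Moreover $|\Phi_\tau(1)|$ is bounded by the norms of $\Phi_\tau$ and of its derivative along $a(y)$. Taking $j$ large completes the proof.
\end{proof}

\section{Poincar\'e series and the summation formula}\label{s:global}

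\subsection{The spectral side}

For $f\in C_c^\infty(N(\A)\bs G(\A),\psi)$, let $\mathcal P_f(g)=\sum_{\gamma\in N(\Q)\bs G(\Q)}f(\gamma g)$. Let $\mathcal P$ be the series attached to $\Theta\otimes\bigotimes_pf_{(1,1),p}$. We normalize measures so that $N(\Q_p)\bs N(\Q_p)K_p$ has volume $1$. Let $\nu$ be the spectral measure of $\mathcal P$ in $L^2(G(\Q)\bs G(\A))$.

The inner product of $\mathcal P$ with an automorphic form unfolds to an integral of the Whittaker coefficient of that form. Hence $\nu$ is carried by generic cuspidal representations, and by representations unitarily induced from cusp forms on proper Levi subgroups. All of them are unramified at every prime and contain $\rho$.

A generic cuspidal $\pi$ lifts to $\GL(4)$, either to a cuspidal representation or to a sum of two cuspidal representations of $\mathrm{PGL}(2)$ \cite{CKPSS,GRS}. The exponents of a unitary cuspidal representation of $\GL(n)$ are at most $\frac12-\frac1{n^2+1}$ at every place~\cite{MS}. So Lemma~\ref{lm:gap} applies on the support of $\nu$.

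\begin{lemma}\label{lm:weights}
The generic cuspidal representations of level $1$ with $\pi_\infty=\pi_k$ correspond bijectively to the forms $F\in\fam$, with the same Satake parameters. The representation $\pi_F$ attached to $F$ has mass
$$
\nu(\pi_F)=c_k/L(1,F,\Ad),
$$
where $c_k$ does not depend on $F$.
\end{lemma}

\begin{proof}
There is no cusp form of weight $2$ and level $1$, so such a representation has a cuspidal lift. The forms in $\fam$ also have cuspidal lifts. The bijection follows from Arthur's multiplicity formula~\cite{Ar,Sch} and from descent~\cite{GRS}.

Chen and Ichino~\cite[Th.~1.1]{CI} prove that a vector of $\pi_F$ with prescribed archimedean Whittaker function, and normalized spherical ones at the primes, has squared norm $L(1,F,\Ad)$ times a constant depending only on the archimedean data. Unfolding gives the formula for $\nu(\pi_F)$.
\end{proof}

By Weissauer's theorem~\cite{Wei}, each $\pi_F$ is tempered at every prime.

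\subsection{The summation formula}

Recall the adelic Kuznetsov formula for $\GL(2)$ (\cite{CPS1}, \cite[\S2.2]{MV}). For $\Phi=\otimes\Phi_v\in C_c^\infty(N_2(\A)\bs\GL(2,\A),\psi)$,
\begin{multline}\label{eq:kuz}
\int_{\A/\Q}\sum_{\gamma\in N_2(\Q)\bs\GL(2,\Q)}\Phi(\gamma n(x))\overline{\psi(x)}\,dx\\
=\int J_{\tau_\infty}(\Phi_\infty)\prod_pL(1,\tau_p\times\tilde\tau_p)J_{\tau_p}(\Phi_p)\,\frac{d\tau}{L^*(\tau)} .
\end{multline}
Here $\tau$ runs over the unitary cuspidal representations, and over the sums $\chi_1|\cdot|^{z_1}\boxplus\chi_2|\cdot|^{z_2}$ with $\chi_i$ of finite order and $z_i\in i\R$. Up to absolute constants, $d\tau$ is counting measure in the discrete parameters and Lebesgue measure in the twists. We have $L^*(\tau)=L(1,\tau,\Ad)$ in the cuspidal case, and otherwise
$$
L^*(\tau)=L(1+z_1-z_2,\chi_1\bar\chi_2)L(1-z_1+z_2,\bar\chi_1\chi_2).
$$

\begin{theorem}[Summation formula]\label{th:formula}
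For every admissible $m$ and every index $t$,
$$
\int m(\Delta_\pi)\lambda_\pi(t)\,d\nu(\pi)=\mathbf 1_{t=(1,1)}\int m(\Delta_\pi)\,d\mu_\infty(\pi)+\K_1(t)+\K_2(t),
$$
where
\begin{align*}
\K_1(t)&=\sum_\chi\int_{(1-\eta)}M_\infty(s,\chi_\infty)\prod_p\frac{M_p(s,\chi_p;t)}{1-p^{-1}}\,ds,\\
\K_2(t)&=\sum_{d\geq1}\int_{c(\tau)\mid d}J_{\tau_\infty}\bigl(\Phi_\infty V_d(|\det|)\bigr)\,b(d,t;\tau)\frac{d\tau}{L^*(\tau)} .
\end{align*}
Here $\chi$ runs over the Hecke characters of finite order, $b(d,t;\tau)=\prod_pb_p(v_p(d),t;\tau_p)$, and $V_d\in C_c^\infty(\R_{>0})$ is any function with $V_d(t_1t_2/d^2)=1$. The terms of the two sums vanish unless, respectively,
\begin{equation}\label{eq:ranges}
c(\chi)^4\leq t_1t_2k^{-2+3\eta},\qquad d^2\leq t_1t_2k^{-4+5\eta}.
\end{equation}
In particular, $\nu$ is a probability measure.
\end{theorem}

\begin{proof}
Forming Poincar\'e series commutes with Hecke operators. It also commutes with $m(\Delta)$, by uniqueness for the wave equation. So the left side is the inner product of the series of $\Theta_m\otimes\bigotimes f_{t,p}$ with $\mathcal P$. Unfolding $\mathcal P$, it becomes
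$$
\int_{N(\Q)\bs N(\A)}\mathcal P_f(n)\overline{\psi(n)}\,dn,\qquad f=f_m\otimes\bigotimes_pf_{t,p}.
$$
Apply the Bruhat decomposition. As usual, only the Weyl elements $w_0w_M$ contribute, where $w_M$ is the longest element of a standard Levi subgroup. The identity gives $f(1)$, which is the first term.

The cell of $w'$ gives the finite sum $\sum_{y\in\Q^\times}\prod_vO_{f_v}(y)$. Expand the finite part in characters of $\hat\Z^\times$, which we identify with the characters $\chi$. By Proposition~\ref{pr:key}(1) and Mellin inversion,
$$
\sum_\pm\chi_\infty(\pm1)O_\infty(\pm y)=\int_{(1-\eta)}M_\infty(s,\chi_\infty)y^{s+1/2}ds\qquad(y>0).
$$
This integral converges absolutely, by Stirling's formula. Summing over $y>0$ produces the Euler product in $\K_1(t)$, which converges absolutely by Lemma~\ref{lm:M}. The factors $1-p^{-1}$ are the volumes of $\Z_p^\times$.

For a non-zero term we need $|y|_p\geq|t_1t_2|_p$ for all $p$, by Lemma~\ref{lm:iwasawa}. We also need $|y|_p=c(\chi_p)^4$ when $\chi_p$ is ramified, by Lemma~\ref{lm:M}. Thus $y\leq t_1t_2/c(\chi)^4$, and Lemma~\ref{lm:support} gives the first range.

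The two remaining cells together form $\iota(\GL(2))UwU$. Modulo $N(\Q)$, its rational points are the $\iota(\gamma)wu$ with $\gamma\in N_2(\Q)\bs\GL(2,\Q)$ and $u\in U(\Q)$. The group $\iota(N_2)$ commutes with $w$ and preserves the character of $U$. So these cells contribute the left side of~\eqref{eq:kuz}, with $\Phi=\otimes\Phi_{f_v}$.

Split $\Phi$ according to $d=\prod p^{i_p}$, using the pieces $\Phi^{(i_p)}$. In the piece $d$ we have $|\det\gamma|_\infty=t_1t_2/d^2$. We may therefore insert $V_d$, and Lemma~\ref{lm:support} gives the second range. Now~\eqref{eq:kuz} and Lemma~\ref{lm:b} give $\K_2(t)$.
\end{proof}

\section{Averages over primes}\label{s:primes}

From now on we assume GRH. We study
$$
S(\pi)=\sum_p\frac{\lambda_\pi(p)\log p}{\sqrt p}\,\hat\varphi\Bigl(\frac{\log p}R\Bigr).
$$
For $y\geq1$, write $\hat\varphi(\log y/R)=\sum_PV_P(y/P)$. Here $P\leq2k^{2\alpha}$ runs over the powers of $2$, and the $V_P$ are uniformly smooth and supported in $[\frac12,2]$. For $h=\lambda(t)$, put
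$$
E_h(s)=\prod_p\frac{1-p^{-2s}}{1-p^{-1}}M_p(s,1;t),
$$
and extend this linearly in $h$. By Lemma~\ref{lm:M}, the product converges absolutely for $\frac25\leq\sigma<1$. We have $\gamma(\frac12,\pi_p)=1$ for tempered unramified $\pi_p$, and therefore
\begin{equation}\label{eq:half}
E_h(\tfrac12)=\int h\,d\mu .
\end{equation}
For a tempered representation $\pi$ of $G(\R)$, define
$$
\M(\pi,h)=\sum_{P>k}\int_{(3/5)}P^{s-1/2}\tilde V_P(s-\tfrac12)\,\gamma(s,\pi)\,\zeta(2s)E_h(s)\,ds .
$$

\begin{proposition}\label{pr:primes}
Let $m$ be admissible, and let $h=\lambda(t)$ with $t_1\leq k^\eta$. Then
$$
\int m(\Delta_\pi)h(\pi)S(\pi)\,d\nu=\int m(\Delta_\pi)\Bigl(\int hS\,d\mu+\M(\pi,h)\Bigr)d\mu_\infty(\pi)+O\bigl(k^{-1/2}+k^{(3\alpha-7)/2+O(\eta)}\bigr).
$$
\end{proposition}

If $P\leq k$, then $\lambda(t)\lambda(p)$ is a combination of functions $\lambda(t')$ with $t_1't_2'\leq2k^{1+2\eta}$. By~\eqref{eq:ranges}, only the first term of Theorem~\ref{th:formula} occurs. If $P>k$, then $\lambda(t)\lambda(p)=\lambda(pt_1,t_2)$, and only $\K_1$ and $\K_2$ occur. So we must evaluate, for $P>k$,
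$$
\Sigma_i(P)=\sum_p\frac{\log p}{\sqrt p}V_P\Bigl(\frac pP\Bigr)\K_i(pt_1,t_2),\qquad i=1,2 .
$$

\subsection{Preliminary estimates}

\begin{lemma}\label{lm:grh}
Let $\Pi$ be a unitary cuspidal representation of $\GL(1)$ or $\GL(2)$, or the lift of a generic cuspidal representation of $G$ of level $1$. Then, for every $\varepsilon>0$,
$$
\sum_p\lambda_\Pi(p)(\log p)V(p/P)\ll_{V,\varepsilon}P^{1/2}(PC(\Pi))^\varepsilon,
$$
except that for $\Pi=|\cdot|^{-z}$ one must subtract $P^{1+z}\tilde V(1+z)$ from the left side.
\end{lemma}

\begin{proof}
With prime powers included, this is the explicit formula~\cite[Ch.~5]{IK}. Let $a_p\leq\sqrt p$ be the largest modulus of a Satake parameter at $p$. The higher powers contribute $O(P^{1/2+\varepsilon}\sum_{p\leq P}a_p^2/p)$.

We have $a_p^2\ll1+|\lambda_\Pi(p)|^2+|\lambda_{\wedge^2\Pi}(p)|$. Moreover $\wedge^2\Pi$ is automorphic~\cite{Kim}. So the Rankin--Selberg bounds of Li~\cite{Li} give $\sum_{p\leq P}a_p^2/p\ll(PC(\Pi))^\varepsilon$.
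\end{proof}

For tempered $\pi$ and $\tau$ over $\R$, and $\frac12\leq\sigma\leq1-\eta$, Stirling's formula gives
\begin{equation}\label{eq:stirling}
\gamma(\sigma+ir,\pi\times\tau)\ll C(\pi\times\tau|\cdot|^{ir})^{1/2-\sigma}.
\end{equation}
Put $C_\pi(r)=C(\pi\times|\cdot|^{ir})$. Since $\pi$ is self-dual, $C_\pi(r)\gg(1+|r|)^2$.

\begin{lemma}\label{lm:cond}
Let $\pi$ lie in the support of $\mu_\infty$, let $T\leq k^3$, and let $I$ be an interval of length $O(T)$. Then
$$
\int_\R C_\pi(r)^{-1/2+2\eta}dr\qquad\text{and}\qquad\sum_{2\leq b\ll T}b\int_IC(\pi\times\DS_b|\cdot|^{ir})^{-1/2+\eta}dr
$$
are $\ll k^{O(\eta)}$. If $\pi$ is good, they are $\ll k^{-1+O(\eta)}$.
\end{lemma}

\begin{proof}
We always have $C_\pi(r)\gg\prod_{j=1}^4(1+|r-r_j|)$ for some real $r_j$. For good $\pi$, two of the factors can be replaced by $k+|r|$, by Lemma~\ref{lm:gap}. H\"older's inequality gives the claims for the first quantity.

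For the second, write the parameter of $\pi$ as a sum of two pieces of dimension $2$. Each is a twist of some $\DS_{b_j}$, or a sum of two characters, in which case we put $b_j=0$. Then, for some real $r_j$,
$$
C(\pi\times\DS_b|\cdot|^{ir})^{1/2}\gg\prod_{j=1}^2(b+b_j)(1+|b-b_j|+|r-r_j|).
$$
By the Cauchy--Schwarz inequality in $(b,r)$, the quantity is $\ll T^{O(\eta)}(1+\max b_j)^{-1+2\eta}$. For good $\pi$ we have $\max b_j\geq\ell$.
\end{proof}

\subsection{The $\GL(1)$ term}

By~\eqref{eq:ranges}, we may sum over $c(\chi)\leq k$, independently of $p$. On the line $\sigma=1-\eta$, Lemma~\ref{lm:M} shows that the Euler product for $(pt_1,t_2)$ is the one for $t$, multiplied by
$$
\overline{\chi(p)}p^{s-1}+O(p^{-\sigma}).
$$
The product for $t$ is $\ll k^{O(\eta)}c(\chi)^{-2}$. By Lemma~\ref{lm:grh}, the sum over $p$ equals
$$
\mathbf 1_{\chi=1}P^{s-1/2}\tilde V_P(s-\tfrac12)+O((k|s|)^\eta).
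$$
We have $\sum_{c(\chi)\leq k}c(\chi)^{-2}\ll\log k$. So by~\eqref{eq:stirling}, Lemma~\ref{lm:cond} and~\eqref{eq:mass}, the error contributes $O(k^{-1+O(\eta)})$. In the main term we move the contour to $\sigma=\frac35$, and obtain
\begin{equation}\label{eq:s1}
\sum_{P>k}\Sigma_1(P)=\int m(\Delta_\pi)\M(\pi,h)\,d\mu_\infty(\pi)+O(k^{-1+O(\eta)}).
\end{equation}

\subsection{The $\GL(2)$ term}

Fix $d$, and put $X=Pt_1t_2/d^2$ and $T=X^{1/2}k^{-1+6\eta}$. By~\eqref{eq:ranges} we may assume that $X\geq k^{4-6\eta}$. Then $T\geq k$ and $d\leq k^{1/3+O(\eta)}$, so $p\nmid d$.

Take $V_d=V(\cdot/X)$, where $V$ is fixed and equals $1$ on $[\frac12,2]$. Put $H(\tau)=J_{\tau_\infty}(\Phi_\infty V_d(|\det|))$, which does not depend on $p$. By Lemma~\ref{lm:b}, the contribution of $d$ to $\Sigma_2(P)$ is
\begin{equation}\label{eq:d}
\int_{c(\tau)\mid d}H(\tau)\,b(d,t;\tau)\sum_p\frac{\overline{\lambda_\tau(p)}\log p}{p^{3/2}}V_P\Bigl(\frac pP\Bigr)\frac{d\tau}{L^*(\tau)} .
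\end{equation}
The range $|\tau_\infty|\geq T$ is negligible, by Lemma~\ref{lm:support}. In the remaining range, Lemma~\ref{lm:grh} shows that the sum over $p$ is $O(P^{-1}k^\eta)$, apart from polar terms. These occur when $\tau$ is Eisenstein and $\chi_1$ or $\chi_2$ is trivial.

\medskip
\textbf{Step 1 (the non-polar part).} The local exponents of $\tau$ are at most $7/64$ \cite[App.~2]{Kim}. So Lemma~\ref{lm:b} gives
$$
b(d,t;\tau)\ll k^{O(\eta)}d\,c(\omega_\tau)^{-1/2}.
$$
Fix the finite order part of $\omega_\tau$, and restrict $\tau_\infty$ to a unit box. We use the standard upper bound in Weyl's law for $\Gamma_0(d)$ with character, and the bound $L^*(\tau)\gg k^{-\eta}$ \cite{HL}. They show that this set has measure $\ll k^{O(\eta)}d\,e(\tau_\infty)$ for $d\tau/L^*(\tau)$. Here $e=T$ for the unitary principal series, $e=b$ for twists of $\DS_b$, and $e=1$ for the complementary series.

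Since $\sum_{\omega\bmod d}c(\omega)^{-1/2}\ll d^{1/2+\eta}$, the non-polar part of~\eqref{eq:d} is
$$
\ll k^{O(\eta)}P^{-1}d^{5/2}\sum_{\text{boxes}}e\cdot\sup|H| .
$$
We claim that
\begin{equation}\label{eq:boxes}
\sum_{\text{boxes}}e\cdot\sup|H|\ll XT^{3/2}k^{-2+O(\eta)} .
\end{equation}

For tempered $\tau_\infty$, apply~\eqref{eq:key} with $\sigma=1-\eta$. We have $\tilde V_d(s)=X^s\tilde V(s)$, which decays rapidly in $s$. We also have $\gamma(2s-1,\omega)^{-1}\ll(T|s|)^{1/2}$. Now use~\eqref{eq:stirling}, Lemma~\ref{lm:cond} and~\eqref{eq:mass}. The principal series contribute
$$
\ll XT^{3/2}\int\Bigl(\int_\R C_\pi(r)^{-1/2+\eta}dr\Bigr)^2d\mu_\infty(\pi)\ll XT^{3/2}k^{-2+O(\eta)} .
$$
The discrete series contribute $\ll XT^{1/2}k^{-1+O(\eta)}$, which is enough because $T\geq k$.

For a complementary series twisted by $|\cdot|^{ir}$, take $\sigma=\frac34$. The ratio of gamma factors is then $\ll C_\pi(r+\mathrm{Im}\,s)^{-1/2}$. The contribution is $\ll X^{3/4}k^{-1+O(\eta)}\ll Xk^{-2+O(\eta)}$. This proves~\eqref{eq:boxes}.

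Summing over $d$, the non-polar part of $\Sigma_2(P)$ is
\begin{equation}\label{eq:s2}
\ll k^{O(\eta)}\sum_{d\leq k}\frac{d^{1/2}}{k^2}\Bigl(\frac{P^{1/2}}{dk}\Bigr)^{3/2}\ll P^{3/4}k^{-7/2+O(\eta)} .
\end{equation}

\medskip
\textbf{Step 2 (the polar part).} By symmetry, it suffices to take $\tau=|\cdot|^{z_1}\boxplus\chi|\cdot|^{z_2}$ with $c(\chi)\mid d$, and to bound
$$
\iint_{|z_2|\leq T}\frac{P^{z_1-1/2}\,\tilde V_P(z_1-\frac12)\,H(\tau)\,b(d,t;\tau)}{L(1+z_1-z_2,\bar\chi)L(1-z_1+z_2,\chi)}\,dz_1\,dz_2 .
$$
Express $H$ by~\eqref{eq:key} with $\sigma=1-\eta$. Express the factors $b_q$, for primes $q\mid dt_1$, by~\eqref{eq:key} with $\sigma=\frac34$. At each of these places the ratio of gamma factors is
$$
\frac{\gamma(s+z_1,\pi)\,\gamma(s+z_2,\pi\times\chi)}{\gamma(2s-1+z_1+z_2,\chi)} .
$$
It is holomorphic for $-\frac12+2\eta\leq\mathrm{Re}\,z_1\leq0$. In this strip the factors $L(1,\tau_q\times\tilde\tau_q)$ are holomorphic and bounded. By GRH, the inverses of the two Dirichlet $L$-functions are holomorphic there and $\ll(k(1+|z_1|))^\eta$. We move $z_1$ to the left edge of the strip.

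At the real place, we now have $\gamma(s+z_1,\pi)\ll1$, and the denominator has modulus $1$. Hence $\int|H|\,|dz_2|\ll Xk^{-1+O(\eta)}$, by Lemma~\ref{lm:cond} and~\eqref{eq:mass}. At a prime $q$ the ratio is $\ll c(\chi_q)^{-1}$, so $b(d,t;\tau)\ll k^{O(\eta)}d^{3/2}c(\chi)^{-1}$. The integral over $z_1$ converges rapidly thanks to $\tilde V_P$. The polar part of $\Sigma_2(P)$ is therefore
\begin{equation}\label{eq:s3}
\ll k^{-1+O(\eta)}\sum_{d\leq k^{1/3+O(\eta)}}d^{-1/2}\ll k^{-5/6+O(\eta)} .
\end{equation}
Proposition~\ref{pr:primes} follows from~\eqref{eq:s1}, \eqref{eq:s2} and~\eqref{eq:s3}. \qed

\subsection{The main term}

Let $\|h\|_*$ be the supremum of $|E_h(s)|$ for $\frac25\leq\sigma\leq\frac35$.

\begin{lemma}\label{lm:main}
For tempered $\pi$ we have $\M(\pi,h)\ll R^2\|h\|_*$. Moreover,
$$
\M(\pi_k,h)=(-1)^k\frac R2\int_1^\infty\hat\varphi(x)dx\int h\,d\mu+O(\|h\|_*).
$$
\end{lemma}

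\begin{proof}
For the first claim, move the contour to $\sigma=\frac12+1/R$.

For the second, note that $\gamma(\frac12,\pi_k)=(-1)^k$, and that $\gamma(s,\pi_k)\ll k^{1-2\sigma}|s|$ in the strip. A term with $P\leq k^2$ is thus $O((P/k^2)^{1/10}\|h\|_*)$. For $P>k^2$, move the contour to $\sigma=\frac25$, crossing the pole of $\zeta(2s)$. By~\eqref{eq:half}, the term equals
$$
\tfrac12(-1)^k\tilde V_P(0)\int h\,d\mu+O\bigl((P/k^2)^{-1/10}\|h\|_*\bigr).
$$
Finally, $\sum_{P>k^2}\tilde V_P(0)=R\int_1^\infty\hat\varphi(x)dx+O(1)$.
\end{proof}

\section{Applications}\label{s:app}

\subsection{Removing the weights and the unwanted spectrum}

\begin{proposition}\label{pr:natural}
We have
$$
\frac1{|\fam|}\sum_{F\in\fam}S(\pi_F)=(-1)^k\frac R2\int_1^\infty\hat\varphi(x)dx+O(1).
$$
\end{proposition}

\begin{proof}
Put $Y=k^{\eta/1000}$. We integrate against $\nu$ the product $\Xi$ of the following four functions of $\pi$.
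\begin{itemize}
\item The function $m_0(\Delta_\pi)$, where $m_0(x^2)=(\sin x/x)^{\lfloor\eta\log k\rfloor}$. We have $m_0(0)=1$. On $[\frac1{20},\infty)$ we have $m_0\ll Y^{-5}$, and on $[\ell/2,\infty)$ we have $m_0\ll k^{-A}$ for every $A$.
\item The function $\aleph=(c(\Delta_\pi)-a-a^{-1})(c(\Delta_\pi)-b-b^{-1})$. Here $a^{\pm1},b^{\pm1}$ are the Satake parameters at $2$, and $c(\Delta)=2\cos(\sqrt{\Delta-1/4}\,\log2)$. When $\Delta_\pi=0$, we have $\aleph=2/L(\frac12,\pi_2)$.
\item The polynomial $B_2=\frac12\sum_{2^e\leq Y}\lambda(2^e,1)2^{-e/2}$. When $\Delta_\pi=0$ and $\pi_2$ is tempered, $\aleph B_2=1+O(Y^{-1/3})$.
\item The polynomial $\Lambda=\sum_n\lambda_{\Ad}(n)n^{-1}V(n/Y)$, where the $\lambda_\Ad(n)$ are the coefficients of the adjoint $L$-function. Here $V\geq0$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
\end{itemize}

\emph{The spectral side.} We have $L(s,\Pi_F\times\Pi_F)=\zeta(s)L(s,F,\mathrm{Std})L(s,F,\Ad)$, and $L(s,F,\mathrm{Std})$ is automorphic on $\GL(5)$ \cite{Kim}. So GRH gives $L(s,F,\Ad)^{\pm1}\ll(k|s|)^\varepsilon$ for $\sigma\geq\frac35$. By a contour shift, $\Lambda(\pi_F)=L(1,F,\Ad)+O(Y^{-1/3})$. Lemma~\ref{lm:weights} then gives
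$$
\Xi(\pi_F)\nu(\pi_F)=c_k\bigl(1+O(Y^{-1/4})\bigr).
$$

On the whole support of $\nu$ we have trivially $\aleph B_2\Lambda\ll Y^2$ and $S\ll k^5$. So case (3) of Lemma~\ref{lm:gap} is negligible.

In case (2), an Eisenstein representation is induced from a cusp form of weight $2\ell$ and a character $|\cdot|^{ir}$. Then $\Delta_\pi=\frac14+r^2$, and $2^{ir}$ is a Satake parameter at $2$. Hence $\aleph=0$. A cuspidal representation in case (2) with $\Delta_\pi\leq\ell/2$ has $S(\pi)\ll k^\varepsilon$, by Lemma~\ref{lm:grh}, and $m_0(\Delta_\pi)\ll Y^{-5}$. Since $\nu$ has mass $1$, we conclude that for $Q=1$ and for $Q=S$,
\begin{equation}\label{eq:spec}
\int\Xi Q\,d\nu=c_k\sum_{F\in\fam}\bigl(1+O(Y^{-1/4})\bigr)Q(\pi_F)+O(Y^{-1}).
\end{equation}

\emph{The geometric side.} Expand $\aleph$ in powers of $c$. This gives $\Xi=\sum_{j=0}^2m_0c^jh_j$, and each $m_0c^j$ is admissible by the Paley--Wiener theorem. Each $h_j$ is $\Lambda$ times a polynomial in the Satake parameters at $2$ that is bounded on the tempered set. So $h_j$ is a combination of functions $\lambda(t)$ with $t_1\leq k^\eta$, with coefficients of total size at most $k^\eta$. For small $\eta$, the error from Proposition~\ref{pr:primes} is therefore $O(Y^{-1})$.

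We check that $\|h_j\|_*\ll1$. In the strip $\frac25\leq\sigma\leq\frac35$, we have $\gamma(s,\pi_p)=1+O(p^{-2/5})$ for tempered $\pi_p$. Also $\int\lambda_\Ad(p)d\mu=0$. So the local integral $\int\lambda_\Ad(p^e)\gamma(s,\pi_p)d\mu$ is $O(p^{-2/5})$ for $e=1$, and $O(e^9)$ in general. Summing over $n$ gives $\|h_j\|_*\ll\prod_p(1+O(p^{-7/5}))\ll1$.

The adjoint coefficients do not change when the Satake parameter at one prime is multiplied by $-1$, whereas $\lambda(p)$ changes sign. So $\int\Lambda S\,d\mu=0$, and only $p=2$ contributes to $\int h_jS\,d\mu$.

Because of the factor $m_0$, the representations $\pi\neq\pi_k$ contribute $O(Y^{-1})$ to the integrals against $\mu_\infty$. At $\pi_k$, the polynomial $h=\sum_jc(0)^jh_j$ equals $\Lambda+O(Y^{-1/4})$ on the support of $\mu$. Put
$$
a_k=\mu_\infty(\pi_k)\int\Lambda\,d\mu .
$$
Each $\int\lambda_\Ad(n)d\mu$ is the dimension of a space of invariants, so $a_k\geq\frac12$ by~\eqref{eq:mass}. Theorem~\ref{th:formula}, Proposition~\ref{pr:primes} and Lemma~\ref{lm:main} now give
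$$
\int\Xi\,d\nu=a_k+O(Y^{-1/4}),\qquad
\int\Xi S\,d\nu=a_k(-1)^k\frac R2\int_1^\infty\hat\varphi(x)dx+O(1).
$$
Compare with~\eqref{eq:spec}, using $S(\pi_F)\ll k^\varepsilon$, and divide the second identity by the first.
\end{proof}

\subsection{Low-lying zeros and central values}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We apply the explicit formula~\cite[Th.~5.12]{IK}. The gamma factor contributes $\hat\varphi(0)+O(1/R)$. Cubes and higher powers of primes contribute $O(1/R)$, by temperedness. The coefficient at $p^2$ is $\lambda_\Ad(p)-\lambda_{\mathrm{Std}}(p)-1$. By GRH and the prime number theorem, the squares contribute $\frac12\varphi(0)+O(R^{-1}\log R)$. Hence
$$
D_\varphi(F)=\hat\varphi(0)+\frac12\varphi(0)-\frac2RS(\pi_F)+O\Bigl(\frac{\log R}R\Bigr).
$$
By Proposition~\ref{pr:natural}, the average over $\fam$ is
$$
\hat\varphi(0)+\frac12\varphi(0)-\frac{(-1)^k}2\int_{|x|>1}\hat\varphi(x)dx+O\Bigl(\frac{\log R}R\Bigr).
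$$
The main term is $\hat\varphi(0)+\frac12\int_{-1}^1\hat\varphi$ for even $k$, and $\hat\varphi(0)+\varphi(0)-\frac12\int_{-1}^1\hat\varphi$ for odd $k$. In both cases it equals $\int\varphi W_k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Take $\varphi(x)=(\sin(\pi\alpha x)/(\pi\alpha x))^2$ with $1<\alpha<7/3$, approximated by non-negative Schwartz functions with the same Fourier support. The average order of vanishing at $\frac12$ is at most $2/\alpha-1/(2\alpha^2)+o(1)$ for even $k$. It is at most $1+1/(2\alpha^2)+o(1)$ for odd $k$.

The order has the parity of $k$. So the proportion of forms for which it is not minimal is at most $1/\alpha-1/(4\alpha^2)+o(1)$, respectively $1/(4\alpha^2)+o(1)$. Let $\alpha\to7/3$.
\end{proof}

\section*{Appendix: comparison with $\GL(2)$}

These remarks are for orientation, and are not used above.
\begin{itemize}
\item For forms of weight $k$ on $\SL(2,\Z)$, the conductor is again $k^2$. Expanding the Kloosterman sums of the Petersson formula in Dirichlet characters, as in~\cite{ILS}, gives the analogue of the first two terms of~\eqref{eq:sketch}.
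\item In that family, a twist by $|\cdot|^{ir}$ with $|r|\leq k$ does not increase the conductor. The analogue of the first integral in Lemma~\ref{lm:cond} then has size about $1$, and this argument stops at support $1$. For Siegel forms, the factor $\Gamma(s+\frac12)$ reduces that integral to about $1/k$.
\item The limit $7/3$ comes only from~\eqref{eq:s2}, where no cancellation between different $\tau$ is used.
\end{itemize}

\end{document}
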